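\documentclass[leqno]{amsart}

\usepackage{amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{thm}[subsection]{Theorem}

\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}

\numberwithin{equation}{section}

\newcommand{\sr}{{\rm sr}}
\newcommand{\Um}{{\rm Um}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Spec}{{\rm Spec \,}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}

\begin{document}

\title[Stable rank of affine algebras]
{Stable rank of affine algebras \\
over the algebraic closure of $\mathbb{F}_p(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an affine algebra of dimension $d\ge 2$ over the algebraic
closure of $\F_p(t)$ has stable rank at most $d$. This completes the
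determination of the stable rank of two-dimensional affine algebras over
algebraically closed fields of positive characteristic.
\end{abstract}

\keywords{Stable rank, unimodular row, $SK_1$, reciprocity law}
\subjclass[2020]{19B10 (13C10, 14G15, 19B14, 19E08)}
\maketitle

\section{Introduction}
All rings are commutative, and an {\em affine algebra} is a finitely
generated algebra over a field $k$. The {\em stable rank} $\sr(A)$ of a
ring $A$, which goes back to H. Bass, is the least $n\ge 1$ with the
following property: for every unimodular row $(a_1,\dots,a_n,c)$ there are
$\lambda_i\in A$ such that $(a_1+\lambda_1c,\dots,a_n+\lambda_nc)$ is
unimodular. For an affine $k$-algebra $A$ of dimension $d$ the classical
results are these:
\begin{itemize}
\item[(i)]
One always has $\sr(A)\le d+1$ \cite[Chap. V]{Ba}.
\item[(ii)]
Equality holds for $A=k[x_1,\dots,x_d]$ if $k\subset\R$ \cite{Va2}, or if
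$k$ has Kronecker dimension at least $d$ \cite{Su2}. (The Kronecker
dimension is the transcendence degree over $\F_p$, resp. one more than the
transcendence degree over $\Q$.)
\item[(iii)]
If $k$ is algebraic over a finite field, then $\sr(A)\le\max(2,d)$, by a
theorem of L. Vaserstein and A. Suslin \cite[\S 17]{VS}.
\end{itemize}
For algebraically closed $k$, these results leave the value of
$\sr(k[x,y])$ undecided exactly when $k$ is the algebraic closure of a
global field. We settle the case of positive characteristic.

\begin{thm}\label{thm:main}
Let $k$ be an algebraic closure of $\F_p(t)$ and let $A$ be an affine
$k$-algebra of dimension $d\ge 2$. Then
\[ \sr(A)\le d, \]
with equality for $d=2$ and $d=3$.
\end{thm}

No condition is imposed on the singularities of $A$. In dimension two we
obtain a complete answer, which does not depend on $A$.

\begin{cor}\label{cor:surface}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let
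$A$ be an affine $k$-algebra of dimension two. Then $\sr(A)=2$ if $k$ has
transcendence degree at most one over $\F_p$, and $\sr(A)=3$ otherwise.
\end{cor}

\begin{rmk}
\begin{enumerate}
\item
For $A$ as in Theorem \ref{thm:main}, the facts recalled in
\S \ref{sect:rows} show that $E_{d+1}(A)$ is transitive on unimodular rows
of length $d+1$, that $SL_d(A)\to SK_1(A)$ is onto, and that
\[ SL_{d+1}(A)/E_{d+1}(A)\cong SK_1(A). \]
For non-singular $A$ the last isomorphism is due to Rao and van der Kallen
\cite{RK}.
\item
The proof rests on the vanishing of $SK_1$ for all affine curves over
$\overline{\F_p(t)}$. For smooth curves this is the function field analogue
of Bloch's conjecture that the group $V(C)$ of \S \ref{sect:V} is torsion
over number fields \cite{Bl}. It is predicted by Parshin's conjecture
(see \cite{Ge}), which is known for special surfaces such as products of
curves \cite{So}, \cite{Ka}. A proof of the conjectures of Tate and Parshin
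has been announced in the preprint \cite{Sun}; we make no use of it.
\item
We do not settle the case $k=\overline{\Q}$, since our argument counts
points over finite fields. We also leave open whether equality holds in
Theorem \ref{thm:main} for $d\ge 4$.
\end{enumerate}
\end{rmk}

We collect standard material in \S \ref{sect:review}. The core of the paper
is \S \ref{sect:curves}, where we treat smooth curves by averaging a
reciprocity law over pairs of curves on a surface which meet only in
$\F_q$-rational points. The idea of killing real cocycles on a finite
complex by an $L^2$-estimate is Garland's \cite{Ga}. In \S \ref{sect:end}
we pass to singular curves and then to the stable rank, following the
strategy of \cite{VS}.

\section{Review of stable rank and $SK_1$}\label{sect:review}

\subsection{Unimodular rows}\label{sect:rows}
Write $\Um_n(A)$ for the set of unimodular rows of length $n$. We use the
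following facts; see \cite[Chap. V]{Ba}, \cite{Va1}, \cite{Va2}.
\begin{itemize}
\item[(i)]
We have $\sr(A)\le n$ if and only if $\Um_n(A)\to\Um_n(A/cA)$ is onto for
all $c\in A$. In that case $\Um_n(A)\to\Um_n(A/I)$ is onto and
$\sr(A/I)\le n$, for every ideal $I$.
\item[(ii)]
If $\sr(A)\le n$ and $n\ge2$, then $E_{n+1}(A)$ is transitive on
$\Um_{n+1}(A)$, the map $SL_n(A)\to SK_1(A)$ is onto, and
$SL_{n+1}(A)/E_{n+1}(A)\cong SK_1(A)$.
\item[(iii)]
Let $B$ be noetherian of dimension $\le e$ and let $0\le j<n$. By prime
avoidance, each $E_n(B)$-orbit in $\Um_n(B)$ contains a row
$(b_1,\dots,b_n)$ with $\dim B/(b_{n-j+1},\dots,b_n)\le e-j$.
\end{itemize}

\begin{thm}[{Suslin, \cite{Su1}}]\label{thm:suslin}
Over an affine algebra of dimension $\le d$ over an algebraically closed
field, every stably free module of rank $d$ is free.
\end{thm}

\subsection{The group $V(C)$}\label{sect:V}
For a smooth projective geometrically connected curve $C$ over a field $k$,
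let $SK_1(C)$ be the cokernel of the tame symbol
\[ \partial: K_2(k(C))\to\bigoplus_{x\in C}k(x)^\times. \]
It is functorial for extensions of $k$. The class of $a\in k(x)^\times$ is
written $x\otimes a$. By Weil reciprocity the norms induce a map
$SK_1(C)\to k^\times$, whose kernel is denoted by $V(C)$.

Now let $k$ be algebraically closed. Then $V(C)$ is generated by the
elements $x\otimes a-y\otimes a$. If $U=\Spec B$ is a non-empty affine open
subset of $C$, the localization sequence identifies $SK_1(B)$ with the
cokernel of $K_2(k(C))\to\bigoplus_{x\in U}k^\times$ \cite[V.6]{We}. Since
$U\neq C$, we get a surjection
\begin{equation}\label{eq:onto}
V(C)\twoheadrightarrow SK_1(B).
\end{equation}
The next lemma is well known (cf. \cite[I, \S 5]{BT}).

\begin{lem}\label{lem:tf}
If $k$ is algebraically closed, $V(C)$ is torsion free.
\end{lem}
\begin{proof}
Put $F=k(C)$. The symbols $\{a,f\}$ with $a\in k^\times$ show that $V(C)$
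is the cokernel of a map $K_2(F)\to\Pic^0(C)\otimes k^\times$. The target
is a tensor product of two divisible groups, hence a $\Q$-vector space. So
it is enough to see that $K_2(F)$ is divisible. Let $\ell$ be a prime,
$f,g\in F^\times$ and $F'=F(f^{1/\ell})$. As $F$ is a $C_1$-field, $g$ is
the norm of some $h\in F'$. Therefore
$\{f,g\}=\ell\,\Tr_{F'/F}\{f^{1/\ell},h\}$.
\end{proof}

\section{Case of smooth curves}\label{sect:curves}

The goal of this section is the following vanishing theorem.

\begin{thm}\label{thm:V}
We have $V(C)=0$ for every smooth projective connected curve $C$ over
$\overline{\F_p(t)}$.
\end{thm}

We derive it from a statement about surfaces. Put $\F=\overline{\F}_p$ and
let $S$ be a smooth projective connected surface over $\F$. Curves on $S$
are understood to be closed and integral. By a {\em reciprocity law} on $S$
we mean a family of homomorphisms $\phi_D:\F(D)^\times\to\R$, one for each
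curve $D\subset S$, such that
\[ \sum_D\phi_D(\partial_D\{f,g\})=0\quad\text{for all }f,g\in\F(S)^\times. \]

\begin{thm}\label{thm:law}
For every reciprocity law on $S$ there is a function $b:S(\F)\to\R$ such
that $\phi_D(f)=\sum_{P\in D}v_P(f)\,b(P)$ for all smooth curves
$D\subset S$ and all $f\in\F(D)^\times$.
\end{thm}

\subsection{Local terms}\label{sect:local}
Let $D\subset S$ be a smooth curve. Since $\F^\times$ is torsion, $\phi_D$
factors through the group of principal divisors. Extending it to all
divisors, we find real numbers $c(D,P)$ with
\[ \phi_D(f)=\sum_{P\in D}v_P(f)\,c(D,P). \]
As $\Pic^0(D)$ is torsion, the function $c(D,-)$ is unique up to an
additive constant. For distinct smooth curves $D,E$ set
\[ \langle D,E\rangle=\sum_{P\in D\cap E}(D\cdot E)_P\,
\bigl(c(D,P)-c(E,P)\bigr). \]
If $\sum m_iD_i$ and $\sum n_jE_j$ are principal divisors with smooth
components and no common component, the reciprocity law reads
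\begin{equation}\label{eq:rec}
\sum_{i,j}m_in_j\langle D_i,E_j\rangle=0.
\end{equation}
We have to show that $c(D,P)$ is the sum of a function of $P$ and a
function of $D$. Subtracting such a sum from $c$ preserves \eqref{eq:rec}.

\subsection{Split intersections}
Let $L$ be the sixth power of a very ample line bundle on $S$. Every finite
subscheme of length $\le 7$ imposes independent conditions on $|L|$. Put
$N=\dim|L|$, and let $\sH\subset|L|$ be the open set of smooth members.
These are connected, hence integral.

Let $D_1,\dots,D_r$ be distinct smooth curves and let $\Sigma\subset S(\F)$
have at most two elements. Call $H\in\sH$ {\em admissible} if it contains
$\Sigma$, meets each $D_i$ transversally, and contains no point of
$(D_i\cap D_j)\setminus\Sigma$ for $i\ne j$. By the usual dimension count,
the admissible curves form a dense open subset of the linear system
$\Lambda$ of all members of $|L|$ through $\Sigma$. Put
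\[ e_i=L\cdot D_i-\#(\Sigma\cap D_i)\ge 4. \]
Let $\Gamma$ parametrize the admissible $H$ together with an ordering of
each set $(H\cap D_i)\setminus\Sigma$. It is a torsor over the admissible
locus under the product $\prod_i\mathfrak{S}_{e_i}$ of symmetric groups.
The proof of the next lemma is the classical monodromy argument, as in
\cite{Ha}.

\begin{lem}\label{lem:irr}
The variety $\Gamma$ is irreducible.
\end{lem}
\begin{proof}
Fix $i$. The pairs $(H,Q)$ with $H\in\Lambda$ and
$Q\in(H\cap D_i)\setminus\Sigma$ form a projective bundle $Y_i$ over
$D_i\setminus\Sigma$. Likewise the triples $(H,Q,Q')$ with $Q\neq Q'$ form
a projective bundle over an irreducible variety. Hence the monodromy group
acts $2$-transitively on $(H\cap D_i)\setminus\Sigma$.

Choose $Q\in D_i\setminus\Sigma$ lying on no other $D_j$, and consider the
members of $\Lambda$ which meet $D_i$ with multiplicity $\ge2$ at $Q$.
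Among them, multiplicity $\ge 3$ at $Q$ is one further condition, and so is
non-transversality to a given $D_j$ at a point of $\Sigma\cap D_j$.
Non-transversality to $D_j$ at any other given point is two conditions. So
a general such member $H_0$ meets $D_i$ with multiplicity two at $Q$, and
all its other intersections with the $D_j$ are transversal.

Over the strict henselization of $\Lambda$ at $H_0$, the scheme
$\coprod_jY_j$ is therefore the disjoint union of copies of the base and of
one local piece of degree two. This piece is irreducible because $Y_i$ is
smooth. Thus the monodromy group contains a transposition in
$\mathfrak{S}_{e_i}$ which is trivial in the other factors. By
$2$-transitivity its conjugates generate $\mathfrak{S}_{e_i}$. Hence the
monodromy group is all of $\prod_i\mathfrak{S}_{e_i}$.
\end{proof}

Fix a model of $(S,L)$ over a finite field, and let $\F_q$ run through the
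finite extensions of that field. Suppose that the $D_i$ and the points of
$\Sigma$ are defined over $\F_q$. Call an admissible $H$ {\em split} if $H$
and all points of all $H\cap D_i$ are defined over $\F_q$. By Lemma
\ref{lem:irr} and the Lang--Weil estimate \cite{LW}, as $q\to\infty$,
\begin{equation}\label{eq:count}
\#\{\text{split admissible }H\}
=(1+o(1))\,\frac{q^{N-\#\Sigma}}{\prod_i e_i!}.
\end{equation}
We use this either with fixed curves $D_i$, or with $r\le2$ and
$D_i\in\sH$. The varieties $\Gamma$ which occur are then fibres of finitely
many morphisms of finite type, so the error term is uniform in the $D_i$
and in $\Sigma$.

\subsection{Proof of Theorem \ref{thm:law}}
We distinguish two cases.

{\em 1st case: curves in $\sH$.}
Put $n=L^2$ and let $q$ be large. Pick distinct $D',H'\in\sH$ not defined
over $\F_q$. Apply \eqref{eq:rec} to $D-D'$ and $H-H'$, for distinct
$D,H\in\sH(\F_q)$. It shows that $\langle D,H\rangle$ is the sum of a
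function of $D$ and a function of $H$. By antisymmetry,
$\langle D,H\rangle=w(D)-w(H)$ for some function $w$.

Let $I$ be the set of pairs $(D,P)$ with $D\in\sH(\F_q)$ and
$P\in D(\F_q)$. On $I$ define
\[ g(D,P)=c(D,P)-w(D)/n-b_q(P), \]
where $b_q$ is chosen so that
\begin{equation}\label{eq:mean}
\sum_{D\ni P}g(D,P)=0\quad\text{for all }P\in S(\F_q).
\end{equation}
Write $\|g\|^2=q^{-N-1}\sum_Ig^2$. We claim that $g=0$ for large $q$.

Write $D\sim H$ if $D,H\in\sH(\F_q)$ meet in $n$ distinct $\F_q$-rational
points, and in that case put $G(D,H)=\sum_{P\in D\cap H}g(D,P)$. By
construction,
\begin{equation}\label{eq:sym}
G(D,H)=G(H,D).
\end{equation}
Let $\E$ denote the average over all $(D,H,P,Q)$ with $D\sim H$ and with
$P\ne Q$ in $D\cap H$. Put $M=q^{N-2}$ and $\rho=1/(n-2)!$. By
\eqref{eq:count}, each triple $(D,P,Q)$ with $P\neq Q$ in $D(\F_q)$ occurs
with $(1+o(1))\rho M$ curves $H$. Moreover $\#D(\F_q)=(1+o(1))q$. Hence
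\[ \E[g(D,P)^2]=(1+o(1))\|g\|^2. \]
For the same reason, $\E[g(D,P)g(D,Q)]$ differs by $o(\|g\|^2)$ from the
average over $D$ of $(q^{-1}\sum_Pg(D,P))^2$, which is non-negative.
Therefore
\begin{equation}\label{eq:lower}
\begin{split}
\E[G(D,H)^2]&=n\,\E[g(D,P)^2]+n(n-1)\,\E[g(D,P)g(D,Q)]\\
&\ge(n-o(1))\|g\|^2.
\end{split}
\end{equation}

Next let $\mu(H,P,Q)$ be the mean of $g(D,P)$ over the curves $D\sim H$
through $P$ and $Q$. We bound it by counting common neighbours, as for
quasi-random graphs \cite{CGW}. Fix $P\neq Q$, and consider the graph
defined by $\sim$ on the $(1+o(1))M$ members of $\sH(\F_q)$ through $P$ and
$Q$. Each vertex has $(1+o(1))\rho M$ neighbours. Any two distinct vertices
$D_1,D_2$ have $(1+o(1))\rho^2M$ common neighbours. This follows from
\eqref{eq:count} with $r=2$, since only $O(M/q)$ vertices pass through a
third point of $D_1\cap D_2$. Expanding the square and using the
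Cauchy--Schwarz inequality on the error terms, we get
\begin{equation}\label{eq:codeg}
\sum_{H\ni P,Q}\mu(H,P,Q)^2\le
\frac{2}{M}\Bigl(\sum_{D\ni P,Q}g(D,P)\Bigr)^2
+o(1)\sum_{D\ni P,Q}g(D,P)^2.
\end{equation}

The $\F_q$-members of $|L|$ through $P$ form a projective space of
dimension $N-1$, to which we extend $g(-,P)$ by zero. Distinct points
$Q\ne P$ cut out distinct hyperplanes in it. In this space the number of
hyperplanes through one point exceeds the number through two points by $M$.
Summing over all hyperplanes and using \eqref{eq:mean}, we obtain
\[ \sum_{Q\neq P}\Bigl(\sum_{D\ni P,Q}g(D,P)\Bigr)^2
\le M\sum_{D\ni P}g(D,P)^2. \]
So the sum of \eqref{eq:codeg} over all $P\neq Q$ is at most
$(2+o(q))\sum_Ig^2$. There are $(1+o(1))q^{N+2}$ triples $(H,P,Q)$, whence
$\E[\mu^2]=o(\|g\|^2)$. Another application of Cauchy--Schwarz gives
\begin{align*}
\E[G(D,H)G(H,D)]
&=\E\bigl[\mu(H,P,Q)\bigl(n\,g(H,P)+n(n-1)\,g(H,Q)\bigr)\bigr]\\
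&=o(\|g\|^2).
\end{align*}
Together with \eqref{eq:sym} and \eqref{eq:lower}, this proves the claim.

Now regard
\[ c(H,P)=b(P)+\alpha(H)\qquad(H\in\sH(\F),\ P\in H(\F)) \]
as a system of linear equations in the unknowns $b(P)$ and $\alpha(H)$. By
the claim every finite subsystem is solvable over $\R$, hence so is the
whole system. After modifying $c$ as in \S \ref{sect:local}, we may assume
that $c(H,-)=0$ for all $H\in\sH$.

{\em 2nd case: an arbitrary smooth curve $D_1$.}
Given $P,P'\in D_1$, we must show that $c(D_1,P)=c(D_1,P')$. By Bertini's
theorem there are distinct smooth curves $D_2,D_3$, avoiding $P$ and $P'$,
such that $D_1+D_2-D_3$ is principal. Put $(m_1,m_2,m_3)=(1,1,-1)$. By
\eqref{eq:rec} and the first case, the number
\[ \sum_i m_i\sum_{Q\in D_i\cap H}c(D_i,Q) \]
is the same for all $H$ which are admissible for $D_1,D_2,D_3$ and
$\Sigma=\emptyset$.

Take $q$ large such that $P$, $P'$ and the $D_i$ are defined over $\F_q$.
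Let $X_i$ be the set of $\F_q$-points of $D_i$ lying on no other $D_j$, and
let $X=\bigcup_iX_i$. Define $f:X\to\R$ by subtracting from $m_ic(D_i,-)$
its mean on $X_i$. There is then a constant $\gamma$ with
\[ \sum_{Q\in H\cap X}f(Q)=\gamma\quad\text{for all split admissible }H. \]
Fix $Q\in X$ and average this identity over the split admissible $H$
through $Q$. By \eqref{eq:count}, the proportion of them containing a given
$Q'\in X_j\setminus\{Q\}$ is $(1+o(1))e_j/q$, where $e_j$ is formed with
$\Sigma=\{Q\}$. As $f$ has mean zero on each $X_j$, we find
\[ f(Q)=\gamma+o(\max|f|), \]
uniformly in $Q$. Averaging over $Q$ gives $\gamma=o(\max|f|)$. Hence $f=0$
for large $q$, and in particular $c(D_1,P)=c(D_1,P')$.
\qed

\subsection{Proof of Theorem \ref{thm:V}}
Put $k=\overline{\F_p(t)}$, and let $x,y\in C(k)$ and $a\in k^\times$. By
Lemma \ref{lem:tf} it is enough to show that
$\psi(x\otimes a)=\psi(y\otimes a)$ for every homomorphism
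$\psi:SK_1(C)\to\R$.

Choose a finite extension $K$ of $\F(t)$ containing $a$, and a model $C_K$
of $C$ on which $x$ and $y$ are rational. Let $T$ be the smooth projective
curve over $\F$ with function field $K$. Let $\pi:S\to T$ be a smooth
projective surface with generic fibre $C_K$. The fibres of $\pi$ are
connected, and after blowing up we may assume that their irreducible
components are smooth.

A horizontal curve $D\subset S$ corresponds to a closed point of $C_K$, and
we let $\phi_D$ be the composite
\[ \F(D)^\times\to SK_1(C_K)\to SK_1(C)\xrightarrow{\psi}\R. \]
For vertical $D$ put $\phi_D=0$. This is a reciprocity law; let $b$ be the
function provided by Theorem \ref{thm:law}. The uniqueness statement in
\S \ref{sect:local} shows that $b$ is constant on each vertical curve.
Hence $b=\beta\circ\pi$ for a function $\beta$ on $T(\F)$. The closures of
$x$ and $y$ are sections of $\pi$, so
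\[ \psi(x\otimes a)=\sum_{z\in T}v_z(a)\,\beta(z)=\psi(y\otimes a). \]
This proves the theorem.
\qed

\section{Completion of the proof}\label{sect:end}

We first remove the smoothness hypothesis. Up to the end of
\S \ref{sect:general} we put $k=\overline{\F_p(t)}$.

\begin{thm}\label{thm:sk1}
If $B$ is an affine $k$-algebra of dimension $\le1$, then $SK_1(B)=0$.
\end{thm}
\begin{proof}
We may assume that $B$ is reduced and of pure dimension one. Let $\tilde B$
be its normalization, let $\mathfrak c$ be the conductor, and put
$I=\mathfrak c^2$. The ring $B/I$ is artinian, so $SL(B/I)=E(B/I)$. Thus
every class in $SK_1(B)$ is represented by some
$\sigma\in SL(B,I)=SL(\tilde B,I)$. Consider the exact sequence
\[ K_2(\tilde B/I)\to SK_1(\tilde B,I)\to SK_1(\tilde B). \]
Its last term vanishes by Theorem \ref{thm:V} and \eqref{eq:onto}. The ring
$\tilde B/I$ is a product of rings $k[u]/(u^m)$. Since $k$ is perfect of
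characteristic $p$, we have $K_2(k[u]/(u^m))=K_2(k)$ \cite[Thm. A]{HM}. By
\cite{BT}, the group $K_2$ is torsion for a global function field and
uniquely divisible for an algebraically closed field. Hence $K_2(k)=0$, and
$\sigma\in E(\tilde B,I)$.

Put $\Delta=GL(\tilde B,\mathfrak c)\subset GL(B)$. The group
$[\Delta,\Delta]$ is normal in $GL(\tilde B)$, and it contains
$e_{ij}(uv)=[e_{il}(u),e_{lj}(v)]$ for all $u,v\in\mathfrak c$. So it
contains $E(\tilde B,I)$. We conclude that
$\sigma\in[GL(B),GL(B)]=E(B)$.
\end{proof}

\begin{lem}\label{lem:reduce}
Suppose that $\Um_d(A)\to\Um_d(A/I)$ is onto for every affine $k$-algebra
$A$ of dimension $\le d$ and every ideal $I$ with $\dim A/I<d$. Then
$\sr(A)\le d$ for all such $A$.
\end{lem}
\begin{proof}
Let $c\in A$ and $v\in\Um_d(A/cA)$. Let $J$ be the intersection of the
minimal primes not containing $c$. Then $\dim A/(J+cA)<d$, so the image of
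$v$ over this ring lifts to some $v'\in\Um_d(A/J)$. There is a row over $A$
which reduces to both $v$ and $v'$. It is unimodular, because every maximal
ideal contains $c$ or $J$.
\end{proof}

\subsection{Case of surfaces}\label{sect:surf}
We show that $\sr(A)\le2$ if $\dim A\le 2$, using Lemma \ref{lem:reduce}.
Let $B=A/I$ have dimension $\le1$. Any $v\in\Um_2(B)$ is the first row of a
matrix $\sigma\in SL_2(B)$. The ring $A'=A\times_BA$ is finite over the
diagonal copy of $A$, so it is an affine algebra of dimension $\le2$.
Gluing two copies of $A^2$ along $\sigma$ gives a projective $A'$-module
$P_\sigma$ of rank two \cite[\S 2]{Mi}.

By Theorem \ref{thm:sk1}, the matrix $\sigma\oplus 1_m$ is a product of
elementary matrices for some $m$, and so it lifts to $A$. Hence $P_\sigma$
is stably free, and it is free by Theorem \ref{thm:suslin}. A basis of
$P_\sigma$ yields $\tau_1,\tau_2\in GL_2(A)$ with
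$\sigma\equiv\tau_1\tau_2^{-1}\bmod I$. The first row of
$\tau_1\tau_2^{-1}$ is a unimodular lift of $v$.
\qed

\subsection{General case}\label{sect:general}
Let $d\ge3$, let $\dim A\le d$, and let $B=A/I$ have dimension $<d$.
Elementary matrices lift to $A$. So by Lemma \ref{lem:reduce}, the bound
$\sr(A)\le d$ will follow once $E_d(B)$ is shown to be transitive on
$\Um_d(B)$.

By \S \ref{sect:rows} (iii), each orbit contains a row $(b_1,\dots,b_d)$
for which $B'=B/(b_4,\dots,b_d)$ has dimension $\le 2$. By
\S \ref{sect:surf} and \S \ref{sect:rows} (ii), the group $E_3(B')$ is
transitive on $\Um_3(B')$. Lifting to $E_3(B)$, we may arrange that
\[ (b_1,b_2,b_3)\equiv(1,0,0)\bmod(b_4,\dots,b_d). \]
Adding multiples of $b_4,\dots,b_d$ makes the first entry equal to $1$.
Hence the orbit contains $(1,0,\dots,0)$.
\qed

It remains to bound the stable rank from below.

\begin{lem}\label{lem:lower}
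Let $k$ be any algebraically closed field and let $A$ be an affine
$k$-algebra of dimension $d\ge1$. Put $R=k[x_1,\dots,x_d]$.
\begin{enumerate}
\item We have $\sr(A)\ge2$.
\item Suppose that there are $c\in R\setminus\{0\}$ and
$\sigma\in SL_2(R/cR)$ whose class in $K_1(R/cR)$ has infinite order. Then
$\sr(A)\ge3$.
\end{enumerate}
\end{lem}
\begin{proof}
By \S \ref{sect:rows} (i) we may assume that $A$ is a domain.

(1) The group $A^\times/k^\times$ is finitely generated and $k^\times$ is
not. So the map $A^\times\to k^\times\times k^\times$ given by two distinct
maximal ideals is not onto.

(2) By Noether normalization, $A$ is a finite extension of $R$, say of rank
$m$. If $\sr(A)\le2$, the first row of $\sigma$ lifts to $\Um_2(A)$. The
class of $\sigma$ in $K_1(A/cA)$ then comes from $K_1(A)$.

The $R$-module $A$ has a finite free resolution, which stays exact modulo
$c$. Hence there are transfer maps $K_1(A)\to K_1(R)=k^\times$ and
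$K_1(A/cA)\to K_1(R/cR)$, compatible with reduction modulo $c$. By the
projection formula the second one sends the class of $\sigma$ to
$m[\sigma]$ \cite[V.3]{We}. So $m[\sigma]$ lies in $k^\times$. Its
determinant is $1$, whence $m[\sigma]=0$, contrary to the hypothesis.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}
Equality for $d=2$ follows from Lemma \ref{lem:lower} (1). Let $d=3$, and
put
\[ B=k[u,z]/(uz(1-u-z)-t). \]
This is the coordinate ring of a smooth plane cubic with three points
removed. Since $k$ is algebraically closed and not algebraic over $\F_p$,
the group of $k$-points of an elliptic curve has infinite rank
\cite[Thm. 10.1]{FJ}. Hence there is an invertible $B$-module $J$ of
infinite order.

For $c=xyz(1-xy-z)-t$, the substitution $u=xy$ gives
$k[x,y,z]/(c)=B[x,x^{-1}]$. The module $J\oplus J^{-1}$ is free, so the
automorphism $x\oplus x^{-1}$ defines a matrix
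$\sigma\in SL_2(B[x,x^{-1}])$. Its class in $K_1$ is
$([J]-[J^{-1}])\cdot x$. This has infinite order, because multiplication by
$x$ embeds $K_0(B)$ in $K_1(B[x,x^{-1}])$ \cite[III.3]{We}. Now Lemma
\ref{lem:lower} (2) gives $\sr(A)\ge3$.
\qed

\subsection{Proof of Corollary \ref{cor:surface}}
We have $2\le\sr(A)\le3$ by Lemma \ref{lem:lower} (1) and the bound of
Bass. In transcendence degree zero, $\sr(A)=2$ by \cite[\S 17]{VS}. In
transcendence degree one, this is Theorem \ref{thm:main}.

Suppose that $s,t\in k$ are algebraically independent. The symbol $\{s,t\}$
has infinite order in $K_2(\F_p(s,t))$, as its tame symbol along $s=0$
shows. A field extension is injective on $K_2\otimes\Q$, so $\{s,t\}$ also
has infinite order in $K_2(k)$. For $B=k[x,y]/(xy(1-x-y))$ one has
$SK_1(B)\cong K_2(k)$ \cite{DW}, and $SL_2(B)\to SK_1(B)$ is onto because
$\dim B=1$. Thus Lemma \ref{lem:lower} (2) applies, and $\sr(A)=3$.
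\qed

\end{document}
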